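\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\QQ}{{\mathbb Q}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cZ}{{\mathcal Z}}
\newcommand{\bv}{{\mathbf v}}
\newcommand{\by}{{\mathbf y}}
\newcommand{\bm}{{\mathbf m}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\loc}{{\rm loc}}
\newcommand{\sech}{\operatorname{sech}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\numberwithin{equation}{section}

\title{Relaxation of solitons trapped by delta impurities}
\author{Claude}
\date{Autonomous unpublished manuscript}

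\begin{document}

\begin{abstract}
We prove that the solitons of the focusing Gross--Pitaevskii equation pinned by an attractive delta potential are asymptotically stable in $H^1$, for all frequencies outside a discrete set. We assume neither symmetry, nor smallness of the soliton, nor a spectral condition, nor a Fermi golden rule. A trapped soliton can oscillate about the impurity, and for a weak impurity only harmonics of very high order can carry energy away. We show by an arithmetic argument that one of them does. For a repulsive potential of moderate strength we show that solutions which stay near the pinned soliton become symmetric and approach explicit breathers.
\end{abstract}

\maketitle

\section{Introduction}

This paper is about the solutions of
\begin{equation}\label{eq:nls}
i\partial_t u+\tfrac12\partial_x^2u-q\delta_0(x)u+|u|^2u=0,\qquad u(\cdot,0)=u_0\in H^1(\RR),\qquad q\neq0,
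\end{equation}
which do not leave the impurity. The basic examples are the pinned solitons $e^{i\omega t/2}Q_\omega$, $\omega>q^2$, where
\begin{equation}\label{eq:Q}
Q_\omega(x)=\sqrt\omega\,\sech(\sqrt\omega\,|x|+b),\qquad \tanh b=a:=-q/\sqrt\omega .
\end{equation}
Up to scaling, $a$ is the only parameter. For $q<0$ these are the ground states, and they are orbitally stable \cite{GHW,FOO}. The question is whether a soliton which has been displaced, or given a velocity, returns to rest.

In the linear approximation it need not. For $0<a<a_1:=(\sqrt{10}-\sqrt2)/4=0.437\ldots$ there is an internal mode, in which the soliton rocks from side to side. Its frequency, in units of the soliton frequency, is
\begin{equation}\label{eq:Om}
\Omega(a)=\tfrac12\sigma\sqrt{4-\sigma^2},\qquad \sigma=\sqrt{4-3a^2}-a .
\end{equation}
The function $\Omega$ increases from $0$ to $1$ on $(0,a_1]$, and we define $a_N$ by $\Omega(a_N)=1/N$. Thus $a_2=0.0649\ldots$. For $a_N<a<a_{N-1}$ the first harmonic of the oscillation which can radiate is the $N$-th, and $N\sim\frac12a^{-1/2}$ as $a\to0$. Our main result says that the oscillation dies out nevertheless.

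\begin{thm}\label{th:1}
There is a set $\cZ\subset(0,a_2]\cup\{a_1\}$ such that
\begin{itemize}
\item[(i)] $\cZ\cap[\varepsilon,1)$ is finite for every $\varepsilon>0$,
\item[(ii)] if $a\in\cZ$ then $\Omega(a)$ is rational or a quadratic irrational,
\end{itemize}
and such that the following holds whenever $q<0$, $\omega>q^2$ and $a=|q|/\sqrt\omega\notin\cZ$. For every $\varepsilon>0$ there is $\delta>0$ for which $\|u_0-Q_\omega\|_{H^1}<\delta$ implies
\begin{equation}\label{eq:th1}
e^{-i\theta(t)}u(\cdot,t)\longrightarrow Q_{\omega_+}\quad\text{uniformly on compact sets, as }t\to+\infty .
\end{equation}
Here $|\omega_+-\omega|<\varepsilon$, and $\theta$ is a real $C^1$ function with $\dot\theta(t)\to\omega_+/2$.
\end{thm}

Only one value of $a$ is excluded in the range $0.065<a<1$. Below that range, (ii) gives a criterion which is easy to check. For instance, let $a$ be rational with $4-3a^2$ not a rational square. The conjugate of $\Omega^2$ in $\QQ(\sqrt{4-3a^2})$ is negative, so $\Omega$ has degree four and $a\notin\cZ$. The theorem therefore applies to $\omega=1$ and $q=-1/n$ for every integer $n\ge2$. The convergence has to be local, since the mass which the soliton sheds does not disappear.

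A repulsive impurity behaves differently. The pinned soliton is then unstable, and the solutions which stay near it need not converge to a soliton. The equation has a family of even solutions, which we call \emph{symmetric breathers}, whose modulus is periodic in time. They are given by formula \eqref{eq:br} and include the pinned solitons.

\begin{thm}\label{th:2}
Let $q>0$ and $\omega>2q^2$. There is $\varepsilon>0$ such that if
$$\inf_{\theta\in\RR}\|u(\cdot,t)-e^{i\theta}Q_\omega\|_{H^1}<\varepsilon\quad\text{for all }t\ge0,$$
then there are a symmetric breather $B$ and real functions $\theta(t)$, $s(t)$ with
$$u(\cdot,t)-e^{i\theta(t)}B(\cdot,s(t))\longrightarrow0\quad\text{uniformly on compact sets.}$$
In particular, the odd part of $u$ tends to zero locally.
\end{thm}

We do not treat the values $a\in\cZ$, or the range $q^2<\omega\le2q^2$ when $q>0$. The set $\cZ$ contains the numbers $a_N$, at which a harmonic lies on the edge of the continuous spectrum, and we do not know whether it contains anything else. Both theorems are local in the data. They do not give soliton resolution for arbitrary solutions of \eqref{eq:nls}.

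Holmer, Marzuola and Zworski \cite{HMZ} showed that a fast soliton is split by a repulsive impurity into two outgoing waves, and Datchev and Holmer \cite{DH} treated the attractive case. Those results hold on a time scale logarithmic in the velocity, and in that regime almost no mass stays at the impurity. Capture, and the oscillation which follows it, were studied by Goodman, Holmes and Weinstein \cite{GHW} through numerics and a finite dimensional model. Holmer and Zworski \cite{HZ} proved that for small $q$ a slow soliton obeys Newton's law up to times of order $|q|^{-1/2}\log(1/|q|)$. For \emph{even} data the equation is integrable \cite{BT}, and Deift and Park \cite{DP} used this to find long time asymptotics. The mode \eqref{eq:Om} is odd, so it is absent from their problem. Without symmetry, stability results of asymptotic type were known for small solitons \cite{CM1,MMS1}, and for mass supercritical powers under the assumption that there are no internal modes or resonances \cite{MMS2}.

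Damping of an internal mode by radiation goes back to Sigal \cite{Si}, Buslaev and Perelman \cite{BP}, and Soffer and Weinstein \cite{SW}. It requires a coupling constant to be nonzero, a condition known as the Fermi golden rule. When the resonance has high order this condition is usually assumed, or arranged by varying the nonlinearity \cite{GS,BC,LLY}. For fixed equations it has been verified at low order, as in \cite{KMM1,Ma}. We know of no earlier example in which a golden rule of unbounded order is proved for a given equation.

That proof, in \S\ref{s:fgr}, is the main new ingredient. We do not compute the coupling constants. We suppose that all of them vanish, so that there is a formal oscillating solution which does not radiate. On each half-line it is a multi-soliton whose $j$-th component decays at the rate $\sqrt{1+j\Omega}$. The Lax pair turns the absence of radiation into an algebraic recursion in which these square roots do not occur. Hence the rates of all components that are actually present lie in one finitely generated field. Only finitely many can do so; for algebraic $\Omega$ this follows from Siegel's theorem. Finally, no finite multi-soliton of this kind satisfies the matching conditions.

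The analytic part of the proof adapts known tools. The virial estimate is that of Kowalczyk, Martel and Mu\~noz \cite{KMM2}. The use of a refined profile, and the coupling of a virial estimate with a smoothing estimate for the truncated remainder, follow Cuccagna and Maeda \cite{CM2,CM3}. The linear theory is in \S\ref{s:lin}, Theorem \ref{th:1} is proved in \S\S\ref{s:relax}--\ref{s:fgr}, and Theorem \ref{th:2} in \S\ref{s:rep}.

\section{Linear waves at a pinned soliton}\label{s:lin}

We scale so that the soliton under study is $Q=Q_1$, and we replace $t$ by $2t$. The equation becomes
\begin{equation}\label{eq:main}
i\partial_tu=Hu-2|u|^2u,\qquad H=-\partial_x^2-2a\delta_0:H^1\to H^{-1},\qquad a=-q,
\end{equation}
with solutions $e^{i\omega t}Q_\omega$. It is globally well posed in $H^1$ and conserves
$$M(u)=\int|u|^2,\qquad E(u)=\la Hu,\bar u\ra-\int|u|^4,$$
see \cite{FOO}. The pairing $\la\cdot,\cdot\ra$ is always bilinear. We have $M(Q_\omega)=2(\sqrt\omega-a)$. In this section $a\in(0,1)\setminus\{a_1\}$ or $a\in(-1/\sqrt2,0)$. In the second case we put $\Omega=1-a^2$.

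Linearization at $u=e^{i\omega t}(Q_\omega+v)$ gives $i\partial_t\bv=\cH_\omega\bv$ for $\bv=(v,\bar v)$, where
$$\cH_\omega=J\begin{bmatrix}H+\omega-4Q_\omega^2&-2Q_\omega^2\\-2Q_\omega^2&H+\omega-4Q_\omega^2\end{bmatrix},\qquad J=\begin{bmatrix}1&0\\0&-1\end{bmatrix}.$$
We write $\cH=\cH_1$. On $x>0$ the equation $\cH\bv=\nu\bv$ has the explicit solutions \cite{Ka}
\begin{equation}\label{eq:XY}
\begin{aligned}
X_k&=e^{-kx}\big((k+\tanh(x+b))^2,\,-Q^2\big),&&k^2=1-\nu,\\
Y_l&=e^{-lx}\big(-Q^2,\,(l+\tanh(x+b))^2\big),&&l^2=1+\nu.
\end{aligned}
\end{equation}
For real $\nu$ we take $k,l\in[0,\infty)\cup i[0,\infty)$. A solution on $\RR$ is called \emph{outgoing} if both $\bv(x)$ and $\bv(-x)$ are combinations of $X_k$ and $Y_l$ for $x>0$. Every $L^2$ solution is outgoing.

\begin{lem}\label{L:spec}
For real $\nu$, the outgoing solutions are the multiples of $(Q,-Q)$ at $\nu=0$ and, if $a<a_1$, the multiples of $\xi=(\xi_1,\xi_2)$ and $\check\xi=(\xi_2,\xi_1)$ at $\nu=\Omega$ and $\nu=-\Omega$. The eigenfunction $\xi$ is real, odd if $a>0$, even if $a<0$, and $\la J\xi,\xi\ra>0$.
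\end{lem}

\begin{proof}
Even solutions satisfy $(\partial_x+a)\bv(0+)=0$, and
\begin{equation}\label{eq:robin}
\begin{aligned}
(\partial_x+a)X_k(0)&=(k+a)\,(l^2-a^2,\ 1-a^2),\\
(\partial_x+a)Y_l(0)&=(l+a)\,(1-a^2,\ k^2-a^2).
\end{aligned}
\end{equation}
The determinant of these two vectors is $-(k+a)(l+a)\nu^2$. It vanishes only at $\nu=0$ and, when $a<0$, at $\nu=\pm(1-a^2)$.

Odd solutions vanish at $0$. With $\sigma=k+l$ and $k^2+l^2=2$, the determinant of $X_k(0)$ and $Y_l(0)$ is
$$(k+a)^2(l+a)^2-(1-a^2)^2=\tfrac14\sigma(\sigma+2a)(\sigma^2+2a\sigma+4a^2-4).$$
All roots of this polynomial in $\sigma$ are real. But $\sigma$ is real only for $|\nu|\le1$, and then $\sqrt2\le\sigma\le2$ and $|\nu|=\frac12\sigma\sqrt{4-\sigma^2}$. For the values of $a$ considered there is a root in this interval only when $0<a<a_1$, and it gives \eqref{eq:Om}. At each zero of a determinant the corresponding matrix has rank one.

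Finally, $L_-=H+1-2Q^2$ is nonnegative with kernel spanned by $Q>0$, and $L_-(\xi_1-\xi_2)=\Omega(\xi_1+\xi_2)$. Hence $\Omega\la J\xi,\xi\ra=\la L_-(\xi_1-\xi_2),\xi_1-\xi_2\ra>0$.
\end{proof}

Let $\cD$ be the span of $(Q,-Q)$, $(\partial_\omega Q,\partial_\omega Q)$ and, if $a<a_1$, of $\xi$ and $\check\xi$. It is invariant under $\cH$. The form $\la J\cdot,\cdot\ra$ is nondegenerate on $\cD$, by Lemma \ref{L:spec} and because $\partial_\omega M(Q_\omega)>0$. Let $P$ be the projection onto $\cD$ which is orthogonal for this form. It commutes with $\cH$.

Fix $0<\kappa<1/2$. If $a<a_1$, require also $4\kappa^2<1-n\Omega$ for every integer $n\geq0$ with $n\Omega<1$. We use the Hilbert norm
$$\|v\|_\loc^2=\|e^{-\kappa|x|}v\|_{L^2}^2+|v(0)|^2 .$$

\begin{lem}\label{L:res}
For all $\nu\in\RR$ and all compactly supported $\bv\in H^1(\RR;\CC^2)$ with $(\cH-\nu)\bv\in L^1$,
$$\|\bv\|_\loc\le C\|(\cH-\nu)\bv\|_{L^1}+C\|P\bv\|_{L^2},$$
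where $C$ is independent of $\nu$ and of the support.
\end{lem}

\begin{proof}
Otherwise there are $\nu_j$ and $\bv_j$ with $\|\bv_j\|_\loc=1$ for which the right hand side tends to zero. The first component $v$ of $\bv_j$ solves $-v''+k_j^2v=G_j$. Here $G_j$ is a measure of bounded total mass, made of the potential terms and a term tending to zero in $L^1$. Since $v$ has compact support,
\begin{equation}\label{eq:out}
v'\pm k_jv=\pm\int_{\pm(y-x)>0}e^{-k_j|x-y|}\,dG_j(y).
\end{equation}
The same holds for the second component, with $l_j$ in place of $k_j$. Therefore $\|\bv_j'\|_{L^\infty}\le C$, and $\|\bv_j\|_{L^\infty}\le C|\nu_j|^{-1/2}$ when $|\nu_j|\ge2$. So $\nu_j$ is bounded and $|\bv_j|\le C\la x\ra$.

Along a subsequence, $\nu_j\to\nu$ and $\bv_j\to\bv$ locally uniformly, with $\cH\bv=\nu\bv$, $\|\bv\|_\loc=1$ and $P\bv=0$. Passing to the limit in \eqref{eq:out} shows that the components of $\bv$ satisfy $v_1'\pm kv_1\to0$ and $v_2'\pm lv_2\to0$ as $x\to\pm\infty$. Since $Q$ decays exponentially, the equation has on $x>0$ a basis of solutions asymptotic to the free ones. The conditions just obtained exclude those which behave like $e^{kx}$ or $e^{lx}$, or like $x$ if $k$ or $l$ vanishes. The same argument applies on $x<0$. Thus $\bv$ is outgoing, and Lemma \ref{L:spec} gives $\bv\in\cD$. This contradicts $P\bv=0$.
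\end{proof}

For the rest of this section let $a_N<a<a_{N-1}$, $N\ge2$, so that $(N-1)\Omega<1<N\Omega$. Put $\cX^s=e^{-2\kappa\la x\ra}H^s$. We say that a function has \emph{parity $n$} if it is multiplied by $(-1)^n$ under $x\mapsto-x$. On real pairs of parity $n\ge1$ consider
$$\mathcal L_n=J(\cH-n\Omega):\cX^1\to\cX^{-1}.$$
This is a compact perturbation of a diagonal operator with constant coefficients. It is Fredholm, of index $0$ for $n<N$ and of index $-1$ for $n\ge N$. By Lemma \ref{L:spec}:
\begin{itemize}
\item for $n=1$ the kernel and the cokernel are spanned by $\xi$;
\item for $2\le n<N$ it is invertible;
\item for $n\ge N$ it is injective, and its cokernel is spanned by a real bounded solution $g_n=(g_{n,1},g_{n,2})$ of $\cH g_n=n\Omega g_n$.
\end{itemize}
As $x\to+\infty$, $g_{n,2}\to0$, while $g_{n,1}$ is asymptotic to a nonzero sinusoid of wave number $\sqrt{n\Omega-1}$. Lemma \ref{L:spec} also shows that $L_+=H+1-6Q^2:\cX^1\to\cX^{-1}$ is invertible.

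To see whether the internal mode radiates, replace $u$ and $\bar u$ in \eqref{eq:main} and its conjugate by independent series $e^{it}U(x,z)$ and $e^{-it}V(x,z)$, where $z=e^{-i\Omega t}$. This gives
\begin{equation}\label{eq:formal}
\begin{gathered}
(H+1-\Omega z\partial_z)U=2U^2V,\qquad (H+1+\Omega z\partial_z)V=2UV^2,\\
(U,V)=(Q,Q)+z\,\xi+\sum_{n\ge2}z^n(U_n,V_n).
\end{gathered}
\end{equation}
At order $n$ we must solve $\mathcal L_n(U_n,V_n)=F_n$, where $F_n$ has parity $n$ and is determined by the lower orders. Let $K=K(a)\in[N,\infty]$ be the first order at which there is no solution in $\cX^1$. Finiteness of $K$ is the form of the golden rule that we need.

\begin{prop}\label{p:fgr}
{\rm(a)} If $N=2$ then $K=2$.

{\rm(b)} If $\Omega(a)$ is transcendental, or algebraic of degree at least three, then $K(a)<\infty$.

{\rm(c)} In each interval $(a_N,a_{N-1})$, $K(a)=\infty$ for at most finitely many $a$.
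\end{prop}

This is proved in \S\ref{s:fgr}. We define
$$\cZ=\{a_N:N\ge1\}\cup\{a:K(a)=\infty\}.$$
By the proposition, $\cZ$ has the properties listed in Theorem \ref{th:1}.

Suppose $K<\infty$. The asymptotics of the $g_n$ show that no $g_{n,1}$ lies in the span of the other components. We can therefore choose real $\rho_n\in C_c^\infty$ of parity $n$ with
\begin{equation}\label{eq:dual}
\la\rho_n,g_{n',1}\ra=\delta_{nn'},\qquad\la\rho_n,g_{n',2}\ra=0,\qquad N\le n,n'\le K .
\end{equation}

\begin{lem}\label{L:prof}
There are a profile $\phi(\omega,z)\in\cX^1$ and real functions $\tilde\Omega(\omega,|z|^2)$, $\gamma_n(\omega,|z|^2)$, polynomial in $z,\bar z$ and smooth in $\omega$ near $1$, such that
$$\phi(\omega,0)=Q_\omega,\quad\phi(1,z)=Q+z\xi_1+\bar z\xi_2+O(|z|^2),\quad\tilde\Omega(1,0)=\Omega,\quad\gamma_K(1,0)\ne0,$$
and
\begin{equation}\label{eq:E}
\cE:=(H+\omega)\phi-2|\phi|^2\phi-\tilde\Omega\,(z\partial_z-\bar z\partial_{\bar z})\phi=\sum_{n=N}^K\gamma_nz^n\rho_n+O_{\cX^1}(|z|^{K+1}).
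\end{equation}
\end{lem}

\begin{proof}
By scaling, $\cH_\omega$ has an eigenpair $(\Omega_\omega,\xi_\omega)$ depending smoothly on $\omega$. We seek $\phi=\sum_{j+m\le K}\phi_{jm}z^j\bar z^m$, with $\phi_{jm}$ real of parity $j+m$. We start from $\phi_{00}=Q_\omega$, $(\phi_{10},\phi_{01})=\xi_\omega$ and $\tilde\Omega(\omega,0)=\Omega_\omega$, and use induction on $j+m$.

For $n=j-m\ge0$, the coefficients of $z^j\bar z^m$ and $z^m\bar z^j$ in \eqref{eq:E} give an equation for $J(\cH_\omega-n\Omega_\omega)(\phi_{jm},\phi_{mj})$. If $n=0$ we invert $L_+$, and if $2\le n<N$ we invert $\mathcal L_n$. If $n=1$, the coefficient of $|z|^{2m}$ in $\tilde\Omega$ enters as a free multiple of $J\xi_\omega$, which is transversal to the range; we impose $\la(\phi_{jm},\phi_{mj}),\xi\ra=0$. If $n\ge N$, the coefficient of $|z|^{2m}$ in $\gamma_n$ enters as a free multiple of $(\rho_n,0)$, which is transversal to the range by \eqref{eq:dual}. In each case the linear system is invertible at $\omega=1$, hence for $\omega$ near $1$.

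For $m=0$ and $\omega=1$, this recursion coincides with \eqref{eq:formal} as long as the numbers $\gamma_n(1,0)$ vanish. Hence $\gamma_K(1,0)\neq0$.
\end{proof}

\section{Relaxation}\label{s:relax}

We now prove Theorem \ref{th:1}, assuming Proposition \ref{p:fgr}. If $a>a_1$ there is no variable $z$: we then take $\phi=Q_\omega$, $\cE=0$, $r=0$, and omit Step 3.

By orbital stability \cite{FOO} and the implicit function theorem we can write
\begin{equation}\label{eq:dec}
u=e^{i\theta(t)}\big(\phi(\omega(t),z(t))+v\big),\qquad P\bv=0,\qquad|\omega-1|+|z|+\|v\|_{H^1}\le\varepsilon,
\end{equation}
for all $t\geq0$, with $C^1$ parameters. Here $\varepsilon$ is as small as we wish if $\delta$ is small. Put
$$r_n=\gamma_n(\omega,|z|^2)z^n,\qquad r=\sum_{n=N}^K|r_n|,\qquad\bm=(\dot\theta-\omega,\ \dot\omega,\ \dot z+i\tilde\Omega z).$$
Lemma \ref{L:prof} gives $|z|^K\le Cr$ and $\cE=\sum r_n\rho_n+O_{\cX^1}(\varepsilon r)$.

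We will fix a large number $A$, and then take $\varepsilon\le A^{-2}$. Constants $C$ are independent of $A$, $\varepsilon$ and time. The proof consists of three estimates.

\smallskip
\noindent\textbf{Step 1.} A virial identity bounds $v$ on the scale $A$ in terms of $\|v\|_\loc$ and $r$.

\noindent\textbf{Step 2.} Lemma \ref{L:res} bounds $\|v\|_\loc$ in terms of $r$, up to a small multiple of the norm in Step 1.

\noindent\textbf{Step 3.} Pairing with the waves $g_n$ bounds $r$ by a small multiple of the same norm.
\smallskip

Substituting \eqref{eq:dec} in \eqref{eq:main} gives
\begin{equation}\label{eq:v}
i\partial_tv=(H+\dot\theta)v-2|v|^2v+G+\cE+\cM,
\end{equation}
where
\begin{align*}
G&=-2\big(|\phi+v|^2(\phi+v)-|\phi|^2\phi-|v|^2v\big)\\
&=-4Q^2v-2Q^2\bar v+O(\varepsilon e^{-2\kappa|x|}|v|),\\
\cM&=\bm_1\phi-i\bm_2\partial_\omega\phi-i\bm_3\partial_z\phi-i\bar\bm_3\partial_{\bar z}\phi .
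\end{align*}
Up to $O_{\cX^1}(\varepsilon|\bm|)$, the pair $(\cM,-\bar\cM)$ is an element of $\cD$ of norm comparable to $|\bm|$. Applying $P$ to the equation for $\bv$ gives $|\bm|\le C((\varepsilon+|\bm|)\|v\|_\loc+r)$. Hence
\begin{equation}\label{eq:mod}
|\bm|\le C(\varepsilon\|v\|_\loc+r),\qquad|\dot\theta-1|\le C\varepsilon .
\end{equation}

\subsection{Step 1}
Let $p\ge0$ be smooth and even, with $p=|x|$ for $|x|\ge1$. Put
$$\zeta=e^{-p/A},\qquad w=\zeta v,\qquad\|v\|_A=\|w_x\|_{L^2}+\|v\|_\loc .$$
Since $|w(x)|\le|v(0)|+|x|^{1/2}\|w_x\|_{L^2}$, for $A\ge2/\kappa$ we have
\begin{equation}\label{eq:A}
\begin{gathered}
A^{-1}\|v\|_{L^2(|x|\le2A)}+\|v_x\|_{L^2(|x|\le2A)}\le C\|v\|_A,\\
\|\la x\ra e^{-\kappa|x|}(|v|+|v_x|)\|_{L^2}\le C\|v\|_A .
\end{gathered}
\end{equation}
Let $\Phi(x)=\int_0^x\zeta^2$ and $\mathcal I=\Im\int\Phi\,\bar vv_x$, so that $|\mathcal I|\le CA\varepsilon^2$. Because $\Phi(0)=0$, equation \eqref{eq:v} gives
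\begin{align*}
\dot{\mathcal I}={}&2\|w_x\|_{L^2}^2-\frac1A\int p''|w|^2-2a|w(0)|^2-\int\zeta^2|v|^4\\
&+\Re\int\overline{(G+\cE+\cM)}\,(2\Phi v_x+\Phi'v).
\end{align*}
The computation is justified by regularizing the equation with $(1+\eta H)^{-1}$ and letting $\eta\to0$. By \eqref{eq:mod} and \eqref{eq:A}, the last integral is at most $C(\|v\|_\loc+r)\|v\|_A$ in absolute value.

For the quartic term we integrate by parts as in \cite{KMM2}:
$$\int_1^\infty\zeta^2|v|^4=\int_1^\infty e^{2x/A}|w|^4\le2A\|v\|_{L^\infty}\Big(\int_1^\infty\zeta^2|v|^4\Big)^{1/2}\|w_x\|_{L^2}.$$
The same holds on $x<-1$. Thus $\int\zeta^2|v|^4\le CA^2\varepsilon^2\|w_x\|_{L^2}^2+C\|v\|_\loc^2$, and the first term is absorbed. For every $T>0$ we obtain
\begin{equation}\label{eq:S1}
\int_0^T\|v\|_A^2\,dt\le CA\varepsilon^2+C\int_0^T\big(\|v\|_\loc^2+r^2\big)\,dt .
\end{equation}

\subsection{Step 2}
Let $\chi=\chi_0(x/A)$, where $\chi_0\in C_c^\infty((-2,2))$ equals $1$ on $[-1,1]$. Put $\by=\chi\bv$ and $\mathbf S=(\cE+\cM,-\bar\cE-\bar\cM)$. Then
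\begin{equation}\label{eq:y}
i\partial_t\by=\cH\by+\chi\mathbf S+\mathbf F .
\end{equation}
The term $\mathbf F$ collects the commutator $2\chi'v_x+\chi''v$ and terms bounded by $C\varepsilon|\chi v|$.

On functions supported in $|x|\le2A$ we use the Hilbert norm
$$\|F\|_*=\|\min(\la x\ra,\sqrt A)F\|_{L^2},$$
which satisfies $\|F\|_{L^1}\le C\|F\|_*$. From \eqref{eq:mod}, \eqref{eq:A} and $\varepsilon\le A^{-2}$,
\begin{equation}\label{eq:F}
\|\mathbf F\|_*\le CA^{-1/2}\|v\|_A,\qquad\|\chi\mathbf S\|_*\le C(r+\varepsilon\|v\|_\loc).
\end{equation}
Since $P\bv=0$, we also have $\|P\by\|_{L^2}+\|\bv-\by\|_\loc\le CA^{-1}\|v\|_A$.

Multiply \eqref{eq:y} by a cutoff in time which is supported in $[0,T]$ and equals $1$ on $[1,T-1]$. This creates an additional source, of size at most $C\sqrt A\,\varepsilon$ in $L^2_t$ with values in the norm $\|\cdot\|_*$. Take the Fourier transform in $t$, apply Lemma \ref{L:res} at each frequency, and use Plancherel's theorem. The result is
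\begin{equation}\label{eq:S2}
\int_0^T\|v\|_\loc^2\,dt\le CA\varepsilon^2+C\int_0^T\big(r^2+A^{-1}\|v\|_A^2\big)\,dt .
\end{equation}

\subsection{Step 3}
For $N\le n\le K$ put $y_n=\la J\by,g_n\ra$. Then $|y_n|\le C\sqrt A\,\varepsilon$ and $|y_n|\le CA^{3/2}\|v\|_A$. The operator $J\cH$ is symmetric, and $g_n$ is $J$-orthogonal to $\cD$, because $\cH-n\Omega$ is invertible on $\cD$. Hence \eqref{eq:dual}, \eqref{eq:mod}, \eqref{eq:y} and \eqref{eq:F} give
$$i\dot y_n=n\Omega\,y_n+r_n+O\big(A^{-1/2}(\|v\|_A+r)\big).$$
Since $n\ge2$, we also have
$$i\dot r_n=n\tilde\Omega\,r_n+O(|z|^{n-1}|\bm|)=n\Omega\,r_n+O\big(\varepsilon(\|v\|_\loc+r)\big).$$
Therefore
$$\frac d{dt}(i\,y_n\bar r_n)=|r_n|^2+O\big(A^{-1/2}(\|v\|_A^2+r^2)\big),$$
and summing over $n$ we get
\begin{equation}\label{eq:S3}
\int_0^Tr^2\,dt\le CA\varepsilon^2+CA^{-1/2}\int_0^T\big(\|v\|_A^2+r^2\big)\,dt .
\end{equation}

\subsection{Conclusion}
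For $A$ large, \eqref{eq:S1}, \eqref{eq:S2} and \eqref{eq:S3} combine to give
\begin{equation}\label{eq:int}
\int_0^\infty\big(\|v\|_A^2+r^2+|z|^{2K}\big)\,dt\le CA\varepsilon^2 .
\end{equation}
The functions $|z|^{2K}$ and $\|e^{-\kappa|x|}v\|_{L^2}^2$ have bounded derivatives, so they tend to zero. Since $v$ is bounded in $H^1$, it tends to zero uniformly on compact sets. By \eqref{eq:mod}, $\bm\to0$.

It remains to show that $\omega(t)$ converges. By \eqref{eq:v},
$$\frac d{dt}M(v)=2\Im\int\bar v\,(G+\cE+\cM)=O(\|v\|_\loc^2+r^2),$$
so $M(v)$ has a limit. As $M(u)=M(Q_{\omega(t)})+M(v)+o(1)$ is constant and $M(Q_\omega)$ is strictly increasing in $\omega$, the frequency $\omega(t)$ has a limit $\omega_+$. This proves Theorem \ref{th:1}.

\section{The golden rule}\label{s:fgr}

In this section we prove Proposition \ref{p:fgr}. Put
$$k_m=\sqrt{1-m\Omega}\quad(0\le m<N),\qquad l_j=\sqrt{1+j\Omega}\quad(j\ge0).$$

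\subsection{Reduction to the half-line}
Let $\tau_{-1},\tau_0,\tau_1$ be given by formula \eqref{eq:tau} of the Appendix, with
$$C_m=c_mz^me^{-k_mx},\qquad D_j=d_jz^je^{-l_jx},\qquad c_0=d_0=2e^{-b}.$$
For any constants $c_m,d_j$, the series
\begin{equation}\label{eq:rep}
U=\tau_1/\tau_0,\qquad V=\tau_{-1}/\tau_0
\end{equation}
solve the differential equations \eqref{eq:formal} on $x>0$. They equal $Q$ at $z=0$, and their coefficients decay exponentially. The constants of index $n\geq1$ first appear at order $z^n$, in the form
\begin{equation}\label{eq:first}
c_n\frac{X_{k_n}}{(k_n+1)^2}+d_n\frac{Y_{l_n}}{(l_n+1)^2},
\end{equation}
where the first term is absent for $n\ge N$. These are all the decaying solutions of the homogeneous equation at that order. By induction, any solution of \eqref{eq:formal} up to some order has the form \eqref{eq:rep} on $x\geq0$, up to that order, with unique real $c_m,d_j$.

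Define the boundary values
$$f=U(0,z),\quad h=(\partial_x+a)U(0+,z),\quad f^*=V(0,z),\quad h^*=(\partial_x+a)V(0+,z).$$
A subscript $n$ denotes the coefficient of $z^n$. Since $(U_n,V_n)$ has parity $n$, the matching conditions at the impurity say exactly that
\begin{equation}\label{eq:par}
f,f^*\ \text{are even in $z$},\qquad h,h^*\ \text{are odd in $z$}.
\end{equation}
In particular,
\begin{equation}\label{eq:log}
\text{the even parts in $z$ of $(U_x/U)(0+,z)$ and $(V_x/V)(0+,z)$ equal $-a$.}
\end{equation}

At first order, write $k=k_1$ and $l=l_1$. The condition $f_1=0$ shows that $c_1d_1>0$, and we normalize $\xi$ by $c_1=1$. The proof of Lemma \ref{L:spec} gives $(k+a)(l+a)=1-a^2$, and then \eqref{eq:XY} gives
\begin{equation}\label{eq:h1}
h_1=\frac{(k+a)^2}{(k+1)^2}\,(3l-k+4a)>0 .
\end{equation}

\subsection{The second harmonic}
Let $N=2$ and suppose that \eqref{eq:formal} is solvable at order two. Pairing the two equations with $V$ and $U$ and subtracting shows that $\int_\RR UV\,dx$ has no $z^2$ term. Since $UV=\partial_x^2\log\tau_0$, the series $\partial_x\log\tau_0(0,z)$ has no $z^2$ term either. By \eqref{eq:log} the same is true of $\partial_x\log\tau_1(0,z)$.

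On the other hand, $\tau_1/C_0=1+zA_1+z^2A_2+O(z^3)$, where
$$A_1=\frac{c_1}{c_0}e^{(1-k)x}\Big(1+\frac{(1-k)^2}{(1+k)^2}e^{-2(x+b)}\Big),\qquad A_2=\frac{c_1d_1(1-k)^2e^{-(k+l)x}}{(1+l)^2(k+l)^2}.$$
The coefficient in question is $A_2'-A_1A_1'$ at $x=0$. As $0<k<1$ and $b>0$, we have $A_1A_1'>0$, while $A_2'<0$. This contradiction proves (a).

\subsection{Finite multi-solitons}
From now until the end of \S\ref{s:arith} we assume $K=\infty$. Thus \eqref{eq:rep} and \eqref{eq:par} hold to all orders.

\begin{lem}\label{L:inf}
Infinitely many of the $d_j$ are nonzero.
\end{lem}

\begin{proof}
Suppose not, and let $I_0=\{m:c_m\ne0\}$, $J_0=\{j:d_j\ne0\}$. Both sets contain $0$ and $1$. The functions $\tau_p$ are polynomials in $z$, so \eqref{eq:log} is an identity between rational functions. If $U_x/U$ or $V_x/V$ at $x=0$ has a limit as $z\to\infty$, that limit must be $-a$.

If $|I_0|<|J_0|$, then $\tau_0$ has a single term of top degree in \eqref{eq:tau}. It uses all of $I_0$ and the $|I_0|$ largest elements of $J_0$. The top term of $\tau_1$ is obtained from it by omitting the smallest of these elements, say $j$. Hence $U_x/U\to l_j>0$, a contradiction. If $|I_0|>|J_0|$, the same argument gives $V_x/V\to k_m>0$ for some $m$.

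If $|I_0|=|J_0|$, the top term of $\tau_1$ is indexed by $(I_0,J_0\setminus\{0\})$. The top terms of $\tau_0$ are indexed by $(I_0,J_0)$ and $(I_0\setminus\{0\},J_0\setminus\{0\})$. It follows that $U$ converges to a nonzero multiple of $e^{-x}/(1+\vartheta e^{-2(x+b)})$, where
$$\vartheta=\prod_{m\in I_0\setminus\{0\}}\Big(\frac{1-k_m}{1+k_m}\Big)^2\prod_{j\in J_0\setminus\{0\}}\Big(\frac{1-l_j}{1+l_j}\Big)^2<1 .$$
So at $x=0$,
$$\frac{U_x}U\longrightarrow-\frac{1-\vartheta e^{-2b}}{1+\vartheta e^{-2b}}<-\tanh b=-a,$$
which is again a contradiction.
\end{proof}

\subsection{A recursion without square roots}
Let $\mu(z,k)=\psi_1/\psi_2$ at $x=0$, where $\psi$ is the eigenfunction \eqref{eq:rhp} and $k$ is now a complex variable. At $z=0$ we have $\psi_2=(k+a)/(k+1)$ and $\mu=f_0/(k+a)$. Every coefficient $\mu_n(k)$ is therefore rational, vanishes at infinity, and has its poles in the \emph{fixed} set $\{-a,-k_0,\dots,-k_{N-1}\}$. This is where we use the absence of radiation. By \eqref{eq:ric},
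$$(1-\Omega z\partial_z)\mu=(k^2+2ff^*)\mu-(k-a)f-h-\big((k+a)f^*-h^*\big)\mu^2 .$$

Write $\mu=(k-a)\alpha+\beta$, where $\alpha$ and $\beta$ are functions of $s=k^2-a^2$. Their coefficients are holomorphic in $|s|>1$ and vanish at infinity, and $\beta_0=0$. With $\mathcal T=1-a^2-\Omega z\partial_z-2ff^*$, the equation for $\mu$ is equivalent to
\begin{align}
(\mathcal T-s)\alpha&=-f-f^*(s\alpha^2+\beta^2)+2h^*\alpha\beta-2ah^*\alpha^2,\label{eq:al}\\
(\mathcal T-s)\beta&=-h-2sf^*\alpha\beta+h^*(s\alpha^2+\beta^2)-2af^*\beta^2 .\label{eq:be}
\end{align}
Expand $\alpha=\sum_{j\geq1}\alpha^{(j)}s^{-j}$, and likewise $\beta$. Then $\alpha^{(1)}=f$, $\beta^{(1)}=h$, and
\begin{align*}
\alpha^{(2)}&=\mathcal Tf+f^*f^2,\qquad\beta^{(2)}=\mathcal Th+2f^*fh-h^*f^2,\\
\alpha^{(3)}&=\mathcal T\alpha^{(2)}+f^*(2f\alpha^{(2)}+h^2)-2h^*fh+2a\,h^*f^2,\\
\beta^{(3)}&=\mathcal T\beta^{(2)}+2f^*(f\beta^{(2)}+h\alpha^{(2)})-h^*(2f\alpha^{(2)}+h^2)+2a\,f^*h^2 .
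\end{align*}
By \eqref{eq:par}, $\alpha^{(2)}$ is even in $z$ and $\beta^{(2)}$ is odd. Separating parities in the last two lines gives
\begin{equation}\label{eq:key}
2a\,f^2h^*=\text{odd part of }\alpha^{(3)},\qquad2a\,h^2f^*=\text{even part of }\beta^{(3)} .
\end{equation}
Since $a\ne0$, these identities determine $f^*$ and $h^*$ and close the system.

Call a quadruple of formal series $(\alpha,\beta,f^*,h^*)$ \emph{admissible} if the coefficients of $\alpha,\beta$ are holomorphic in $|s|>1$ and vanish at infinity, and \eqref{eq:par}, \eqref{eq:al}, \eqref{eq:be} hold with $f=\alpha^{(1)}$, $h=\beta^{(1)}$. Every admissible quadruple satisfies \eqref{eq:key}.

\begin{lem}\label{L:uniq}
There is $n_0$ such that any admissible quadruple which agrees with ours up to order $z^{n_0}$ is equal to it.
\end{lem}

\begin{proof}
Let $\Delta$ denote the difference of the two quadruples, and let $n>n_0\ge2$ be the first order at which it is nonzero. Let $\|\cdot\|$ be the supremum norm on $|s|=2$. This norm controls each Laurent coefficient, and in particular $\Delta f_m$ and $\Delta h_m$. Put $e_m=\|\Delta\alpha_m\|+\|\Delta\beta_m\|$.

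For $n\le m\le n+2$, the equations satisfied by the differences are linear, and apart from $\Omega z\partial_z$ they involve only the coefficients of order at most two. The constants below therefore do not depend on $n$. For large $n$ the term $\Omega z\partial_z$ dominates in \eqref{eq:al} and \eqref{eq:be}, and so
\begin{equation}\label{eq:em}
e_m\le\frac Cn\sum_{j=n}^m\big(|\Delta f_j^*|+|\Delta h_j^*|\big),\qquad n\le m\le n+2 .
\end{equation}

Suppose that $n$ is odd, so that $\Delta f^*_n=0$. The first identity in \eqref{eq:key} gives $2af_0^2\,\Delta h_n^*=\Delta\alpha_n^{(3)}$. With \eqref{eq:em} this yields $|\Delta h_n^*|\le C|\Delta h_n^*|/n$. For large $n$ all differences of order $n$ vanish, which is a contradiction.

Suppose that $n$ is even, and put $X=|\Delta f_n^*|$. Then $e_n\le CX/n$. The first identity in \eqref{eq:key}, at order $n+1$, gives $|\Delta h_{n+1}^*|\le C(e_n+e_{n+1})$. Together with \eqref{eq:em}, this shows that
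$$e_n+e_{n+1}+|\Delta h^*_{n+1}|\le CX/n .$$
Now consider \eqref{eq:be} at order $n+2$. Because $\beta_0=0$ and $h_0^*=0$, the quantities $\Delta f_{n+2}^*$, $\Delta f_{n+2}$ and $\Delta\alpha_{n+2}$ do not occur in it. Also $\Delta h_{n+2}^*=0$ by parity. Hence $\|\Delta\beta_{n+2}\|\le CX/n$. The second identity in \eqref{eq:key}, at order $n+2$, reads
$$2a\big(h_1^2\,\Delta f_n^*+2h_1f_0^*\,\Delta h_{n+1}\big)=\Delta\beta^{(3)}_{n+2}.$$
By \eqref{eq:h1}, $X\le CX/n$. For large $n$ we get $X=0$ and $e_n=0$, again a contradiction.
\end{proof}

\subsection{The arithmetic obstruction}\label{s:arith}
Take $n_0\ge N$, and let $\FF\subset\CC$ be the field generated by
$$a,\quad\Omega,\quad k_m,\ c_m\ \ (m<N),\quad l_j,\ d_j\ \ (j\le n_0).$$
Any automorphism of $\CC$ over $\FF$ acts on the coefficients of $f^*,h^*$ and on the rational functions $\alpha_n,\beta_n$. It preserves the equations, the parities and the set of possible poles. So it produces an admissible quadruple which agrees with ours up to order $n_0$. By Lemma \ref{L:uniq} it fixes our quadruple. The fixed field of all such automorphisms is $\FF$, and we conclude that
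$$f_n,\ f_n^*\in\FF\quad\text{for all }n .$$

We claim that for every $n$, either $d_n=0$ or $l_n,d_n\in\FF$. Let $n>n_0$ and assume this for all smaller indices. By \eqref{eq:tau} and \eqref{eq:first},
$$\frac{d_n}{(l_n+1)^2}\Big(-(1-a^2),\ (l_n+a)^2\Big)\in(f_n,f_n^*)+\FF^2=\FF^2 .$$
If $d_n\ne0$, taking the ratio of the components gives $(l_n+a)^2\in\FF$. Since $l_n^2\in\FF$ and $a\ne0$, it follows that $l_n\in\FF$, and then $d_n\in\FF$. This proves the claim. By Lemma \ref{L:inf},
\begin{equation}\label{eq:sq}
1+n\Omega\ \text{ is a square in }\FF\text{ for infinitely many positive integers }n .
\end{equation}

Suppose that $\Omega$ is transcendental. The fields $\QQ(\Omega,\sqrt{1+n\Omega})$, $n\ge1$, are distinct quadratic extensions of $\QQ(\Omega)$. As $\FF$ is finitely generated, the algebraic closure of $\QQ(\Omega)$ in $\FF$ is a finite extension, and it has only finitely many subfields containing $\QQ(\Omega)$. This contradicts \eqref{eq:sq}.

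Suppose that $\Omega$ is algebraic, with three distinct conjugates $\Omega_1,\Omega_2,\Omega_3$. The algebraic numbers in $\FF$ form a number field; let $\mathbb L$ be its Galois closure. For $n$ as in \eqref{eq:sq}, each $1+n\Omega_i$ is a square in $\mathbb L$. Hence
$$y^2=(1+n\Omega_1)(1+n\Omega_2)(1+n\Omega_3)$$
has infinitely many solutions with $n\in\mathbb Z$ and $y\in\mathbb L$. These $y$ are $S$-integers for a fixed finite set of places $S$. Siegel's theorem \cite[Theorem IX.4.3]{Sil} states that $y^2=p(x)$ has only finitely many solutions in $S$-integers of a number field, if $p$ has degree at least three and distinct roots. This contradiction completes the proof of (b).

\subsection{Discreteness}
Suppose that \eqref{eq:formal} is solvable up to order $n-1$ for every $a\in(a_N,a_{N-1})$. Then the constants $c_j,d_j$, $j<n$, are real analytic algebraic functions of $a$ on this interval. Indeed, for $2\le j<N$ they solve a linear system whose determinant is nonzero by Lemma \ref{L:spec}. For $j\ge N$, the constant $d_j$ is determined by the matching condition for $U_j$, in which its coefficient does not vanish, by \eqref{eq:XY} and \eqref{eq:robin}.

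For $n\ge N$, solvability at order $n$ is then the matching condition for $V_n$. This is the vanishing of one real analytic algebraic function of $a$. The interval contains points at which $\Omega$ is transcendental, so by (b) there is a first $n$ for which this function is not identically zero. It has finitely many zeros, and $K(a)=n$ at all other points. This proves (c).

\section{Repulsive impurities}\label{s:rep}

We prove Theorem \ref{th:2}. In the normalization of \S\ref{s:lin} we have $a=-q$ and $0<q<1/\sqrt2$. The internal mode is now even, and it generates exact solutions. They belong to the integrable even problem of \cite{BT,DP}, and we verify them directly.

For $\eta_0>\eta_1\ge q$ put
$$\varrho=\Big(\frac{\eta_0-\eta_1}{\eta_0+\eta_1}\Big)^2,\qquad C_j=c_je^{-\eta_j|x|+i\eta_j^2t},\qquad|c_j|^2=\frac{4\eta_j^2}\varrho\,\frac{\eta_j-q}{\eta_j+q},$$
and $E_j=|C_j|^2/4\eta_j^2$. The symmetric breathers are
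\begin{equation}\label{eq:br}
B=\frac{C_0(1+\varrho E_1)+C_1(1+\varrho E_0)}{1+E_0+E_1+2(\eta_0+\eta_1)^{-2}\Re(C_0\bar C_1)+\varrho^2E_0E_1}.
\end{equation}
This is $\tau_1/\tau_0$ with $k_j=l_j=\eta_j$ and $D_j=\bar C_j$, so it solves the equation for $x\ne0$. At $x=0+$ we have $\varrho E_j=(\eta_j-q)/(\eta_j+q)$, which gives
$$\partial_x\tau_0=-(\eta_0+\eta_1)\tau_0,\qquad\partial_x\tau_1=(q-\eta_0-\eta_1)\tau_1 .$$
Thus $B_x(0+,t)=qB(0,t)$, and $B$ solves \eqref{eq:main}. For $\eta_1=q$ it is a pinned soliton.

Let $\phi(\omega,z)$ be the value of $B$ at $t=0$, for
$$\eta_0=\sqrt\omega,\qquad\eta_1=q\,\frac{1+|z|^2}{1-|z|^2},\qquad c_0>0,\qquad c_1=2\eta_1\varrho^{-1/2}z .$$
This is a real analytic function of $(\omega,z)$ near $(1,0)$, with values in $\cX^1$. It satisfies \eqref{eq:E} with $\tilde\Omega=\omega-\eta_1^2$ and $\cE=0$. Moreover $\phi(1,z)=Q+z\xi_1+\bar z\xi_2+O(|z|^2)$, for a suitable normalization of $\xi$.

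The hypothesis of Theorem \ref{th:2} provides the decomposition \eqref{eq:dec} for all $t\ge0$. Steps 1 and 2 of \S\ref{s:relax} apply with $r=0$. The unstable eigenvalue of $\cH$ plays no role in them, because Lemma \ref{L:res} involves only real frequencies. We obtain $\int_0^\infty\|v\|_A^2\,dt<\infty$. As before, $v\to0$ locally uniformly and $M(v)$ converges. By \eqref{eq:v}, \eqref{eq:mod} and \eqref{eq:A},
$$\frac d{dt}E(v)=2\Im\big\la\overline{Hv-2|v|^2v},\,G+\cM\big\ra=O(\|v\|_A^2),$$
so $E(v)$ converges too. Since $v\to0$ weakly in $H^1$, the conservation laws imply that $M(\phi)$ and $E(\phi)$ converge.

These two quantities are invariant under rotations of $z$, so they are analytic functions of $(\omega,|z|^2)$. At $(1,0)$,
$$\partial_\omega M>0,\qquad\partial_\omega(E+M)=0,\qquad\partial_{|z|^2}(E+M)=\Omega\,\la J\xi,\xi\ra>0 .$$
Hence they are local coordinates, and $\omega(t)$ and $|z(t)|$ converge. The limits determine a breather $B$, and a rotation of $z$ corresponds to a translation of $B$ in time combined with a change of phase. This proves Theorem \ref{th:2}.

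\appendix
\section{Reflectionless solutions}

We recall the classical multi-soliton formulas \cite{ZS,Hi}, \cite[Chapter II, \S5]{FT}. They are rational identities in the parameters and the exponentials, so no reality condition is needed.

Let $k_m$ and $l_j$ be two finite families, each consisting of distinct positive numbers. With $T=it$ put
$$C_m=c_me^{-k_mx+k_m^2T},\qquad D_j=d_je^{-l_jx-l_j^2T}.$$
Define $\CC^2$-valued rational functions of $k$ by the linear system
\begin{equation}\label{eq:rhp}
\psi(k)=\begin{bmatrix}0\\1\end{bmatrix}+\sum_m\frac{C_m\,\varphi(-k_m)}{k+k_m},\qquad\varphi(k)=\begin{bmatrix}1\\0\end{bmatrix}+\sum_j\frac{D_j\,\psi(l_j)}{k-l_j},
\end{equation}
and let $u=\lim_{k\to\infty}k\psi_1$, $u^*=\lim_{k\to\infty}k\varphi_2$. The determinant of the system is $\tau_0$, and
$$u=\tau_1/\tau_0,\qquad u^*=\tau_{-1}/\tau_0,\qquad uu^*=\partial_x^2\log\tau_0,$$
where
\begin{equation}\label{eq:tau}
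\tau_p=\sum_{|I|-|I'|=p}\ \frac{\prod_{m<m'\in I}(k_m-k_{m'})^2\prod_{j<j'\in I'}(l_j-l_{j'})^2}{\prod_{m\in I,\,j\in I'}(k_m+l_j)^2}\ \prod_{m\in I}C_m\prod_{j\in I'}D_j .
\end{equation}
The sum is over subsets $I$, $I'$ of the two index sets.

The matrix $\Psi=[\varphi,\psi]\,e^{(kx+k^2T)J/2}$ has determinant one, and its residue conditions do not depend on $x$ or $T$. So $\Psi_x\Psi^{-1}$ and $\Psi_T\Psi^{-1}$ are polynomials in $k$, and expansion at infinity identifies them as
$$\begin{bmatrix}k/2&-u\\u^*&-k/2\end{bmatrix}\qquad\text{and}\qquad\begin{bmatrix}k^2/2+uu^*&-ku-u_x\\ku^*-u^*_x&-k^2/2-uu^*\end{bmatrix}.$$
Their compatibility condition is
$$u_T=u_{xx}+2u^2u^*,\qquad-u^*_T=u^*_{xx}+2u\,(u^*)^2,$$
which for $u^*=\bar u$ is \eqref{eq:main} away from the impurity. The quotient $\mu=\psi_1/\psi_2$ satisfies
\begin{equation}\label{eq:ric}
\mu_T=(k^2+2uu^*)\mu-(ku+u_x)-(ku^*-u^*_x)\mu^2 .
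\end{equation}

In \S\ref{s:fgr} we have $k_m^2=1-m\Omega$, $l_j^2=1+j\Omega$ and $z=e^{-\Omega T}$. The factor $e^T$ can then be removed from $u$ and $\mu$, and the factor $e^{-T}$ from $u^*$. After this, $\partial_T$ acts on $u$ and $\mu$ as $1-\Omega z\partial_z$. Each power of $z$ involves only finitely many $d_j$, and $\tau_0\neq0$ at $z=0$. The formulas above therefore remain valid for formal series in $z$ when there are infinitely many $d_j$.

\end{document}
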